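\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qm}{q_{\mathrm{min}}}
\newcommand{\pmin}{p_{\mathrm{min}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Prime denominators beyond the exponent $1/3$]{Small prime denominators and the distribution\\ of $\alpha p$ modulo one beyond the exponent $1/3$}
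\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: 11J71, 11N36, 11L07, 11B57}

\begin{abstract}
We prove that there is an absolute constant $\theta>1/3$ such that, for every irrational $\alpha$, the inequality $\|\alpha p\|<p^{-\theta}$ has infinitely many prime solutions. The previous range, $\theta<1/3$, is due to Matom\"aki and was also the best known under the generalized Riemann hypothesis. As an application, we bound the smallest prime denominator in an arbitrary short interval in terms of the smallest denominator.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in rational approximation is how large a denominator one needs in order to reach a given short interval. Write $\qm(x)$ for the smallest denominator of a fraction in $(x-\delta/2,x+\delta/2)$. Chen and Haynes \cite{CH} proved that $\qm$ has mean asymptotic to $(16/\pi^2)\delta^{-1/2}$. Its limit law and its discrete and higher dimensional versions were then studied in \cite{BM,Mar,Shp}.

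For an individual $x$, the size of $\qm(x)$ can be read off from a continued fraction. This is no longer so if the denominator must be prime. The problem then becomes the classical one of finding exponents $\theta$ such that, for every irrational $\alpha$,
\begin{equation}\label{eq.main}
\|\alpha p\|<p^{-\theta}\quad\text{for infinitely many primes }p.
\end{equation}
Here $\|\cdot\|$ is the distance to the nearest integer. Vinogradov obtained every $\theta<1/5$ and Vaughan every $\theta<1/4$. Harman and Jia raised the bound in several steps to $9/28$ (see \cite{Har}), Heath-Brown and Jia \cite{HBJ} reached $16/49$, and in 2009 Matom\"aki \cite{Mat} reached $1/3$.

The value $1/3$ is also the limit of the argument based on the generalized Riemann hypothesis; see the discussion in \cite{HBJ,Mol,NR}. It has been passed for products of two primes by Irving \cite{Irv}, for smooth numbers by Nath and Rahaman \cite{NR}, and over function fields with large constant field by Molla \cite{Mol}. For the problem in the presence of Landau--Siegel zeros, see \cite{LS}. We pass it for the primes themselves, unconditionally.

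\begin{theorem}\label{thm.main}
There is an absolute constant $\theta>1/3$ such that \eqref{eq.main} holds for every irrational $\alpha$.
\end{theorem}

This will follow from a lower bound of the expected order which is uniform over all reduced fractions.

\begin{theorem}\label{thm.count}
There is an absolute constant $\tau>1/3$ with the following property. If $q$ is sufficiently large, $(a,q)=1$, and $X=q^{2/(1+\tau)}$, then
\[\#\left\{X\le p\le 2X:\ 0<\|ap/q\|\le X^{-\tau}\right\}\gg \frac{X^{1-\tau}}{\log X}.\]
\end{theorem}

Let $\pmin(x)$ be the smallest prime denominator of a reduced fraction in $(x-\delta/2,x+\delta/2)$.

\begin{corollary}\label{cor}
There is an absolute constant $c>0$ such that, for all real $x$ and all sufficiently small $\delta$,
\[\pmin(x)\ll\max\left\{\qm(x),\frac1{\delta\,\qm(x)}\right\}^{3/2-c}.\]
In particular, $\pmin(x)\le\delta^{-3/4+c/2+o(1)}$ for every real algebraic irrational $x$.
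\end{corollary}

The gain over $1/3$ is small, and we do not compute it. The proof has two parts. The first is a set of four Type II estimates which remain valid beyond $1/3$. One of them is a narrow version of Irving's estimate \cite{Irv}, and like his it rests on the work of Duke, Friedlander and Iwaniec \cite{DFI}. Another uses H\"older's inequality in the manner of Karatsuba (see \cite{BG}). The other two exploit factorization, as in the work of Deshouillers and Iwaniec \cite{DI} and in \cite{Mat}, and lead to determinant equations. We count their solutions directly from an automorphic kernel, an approach developed by Grimmelt and Merikoski \cite{GM1,GM2}. Our determinants run over a sparse set, so in place of the spectral large sieve we use an eighth moment of Hecke eigenvalues.

The second part is a sieve in the tradition of Harman \cite{Har}. As in Ford and Maynard \cite{FM}, we start from an explicit divisor sum. Ours vanishes on integers with an even number of prime factors, and is efficient enough that all the necessary integrals can be bounded by hand.

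Section \ref{sec.prelim} fixes notation and treats the determinant equation. The Type I and Type II estimates are proved in Section \ref{sec.sums}, and the results stated above in Section \ref{sec.sieve}.

\section{Preliminary results}\label{sec.prelim}

\noindent{\bf Notation:} The letter $p$ always denotes a prime, $e(x)=e^{2\pi ix}$, and $\widehat f(\xi)=\int f(x)e(-x\xi)\dd x$. In $e(\overline m/n)$ the bar denotes inversion modulo $n$. We fix a small $\kappa>0$, then fix $\eta>0$ sufficiently small in terms of $\kappa$, and let $q\to\infty$. All estimates are uniform in $a$, where $(a,q)=1$. We define $X,H,D$ by
\[H=X^{1/3+\eta},\qquad q^2=XH,\qquad D=X^{2/3-2\eta},\]
so that $\tau=1/3+\eta$. We write $A\la B$ if $A\ll X^{C\eta}B$ for an absolute constant $C$. A sequence is \emph{divisor bounded} if it is $O_\varepsilon(X^\varepsilon)$ for every $\varepsilon>0$. We put $\ell(n)=\log n/\log X$. Finally, $\rho(n,t)$ equals $1$ if $n$ has no prime factor below $X^t$, and $0$ otherwise.

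For $T>0$ let
\[\cH(T)=\{n\in\Z:\ |n|\le Tq,\ \|an/q\|\le T/q\}.\]
This set meets $O(1+T)$ residue classes modulo $q$, so $\#\cH(T)\ll(1+T)^2$.

\begin{lemma}\label{lem.lattice}
Suppose that $(d,d')=1$ and $1\le|d'|\le|d|<q/2T$. If $dj$ and $d'j$ lie in $\cH(T)$, then $j\in\cH(T/|d|)$.
\end{lemma}

\begin{proof}
Choose $b\equiv adj$ and $b'\equiv ad'j\pmod q$ with $|b|,|b'|\le T$. Then $d'b-db'$ is divisible by $q$ and is smaller than $q$ in absolute value. Hence $b=dm$ and $b'=d'm$ for some integer $m$. Since $(d,d')=1$, we get $aj\equiv m\pmod q$.
\end{proof}

Next let $G=\mathrm{SL}_2(\R)$, with a fixed Haar measure, and let $\Gamma=\Gamma_0(Q)$. Let $L^2_0$ be the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$, and let $\pi$ be the right regular representation. Write $\partial$ for differentiation along $\mathrm{SO}(2)$, $\mathcal C$ for the Casimir operator, and $\cS(\phi)=\|\phi\|_2+\|\partial\phi\|_2$. For $(n,Q)=1$, let $\Delta_n$ be the set of integer matrices of determinant $n$ whose lower left entry is divisible by $Q$. The normalized Hecke operator is
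\[T_n\phi(x)=n^{-1/2}\sum_{M\in\Gamma\backslash\Delta_n}\phi(n^{-1/2}Mx).\]
The bound $7/64$ of Kim and Sarnak \cite[Appendix 2]{Kim} at the infinite place gives the standard decay estimate (see \cite[\S9.1]{Ven})
\begin{equation}\label{eq.decay}
|(\pi(g)\phi,\phi')_{L^2}|\ll|g|^{-3/4}\cS(\phi)\cS(\phi')\qquad(\phi,\phi'\in L_0^2).
\end{equation}
Here $|g|$ is the matrix norm, and the implied constant does not depend on $Q$.

\begin{lemma}\label{lem.eighth}
For $\phi\in L^2_0$ we have
\[\sum_{(n,Q)=1}\frac{\|T_n\phi\|_2^8}{n^{1+\varepsilon}}\ll_\varepsilon Q^\varepsilon\left(\|\phi\|_2+\|\mathcal C\phi\|_2\right)^8.\]
\end{lemma}

\begin{proof}
By the spectral decomposition and Jensen's inequality, it suffices to show that
\[\sum_{(n,Q)=1}|\lambda(n)|^8n^{-1-\varepsilon}\ll_\varepsilon \big(Q(1+|\Lambda|)\big)^\varepsilon\]
for each system $\lambda$ of Hecke eigenvalues in the spectrum of $L_0^2$, with Casimir eigenvalue $\Lambda$. For Eisenstein series and holomorphic forms, $|\lambda(n)|$ is at most the number of divisors of $n$.

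For Maass forms we argue as in \cite{LY}. The Satake parameters $\alpha_p^{\pm1}$ satisfy $1\le|\alpha_p|\le p^{7/64}$ by \cite{Kim}. Hence the Euler factor of our series is $1+O(|\alpha_p|^8p^{-1-\varepsilon})$. Also $|\alpha_p|^8\ll1+|\lambda(p^4)|^2$. By \cite{Kim}, the symmetric fourth power is an isobaric sum of at most five unitary cuspidal representations $\Pi_i$, of analytic conductor $(Q(1+|\Lambda|))^{O(1)}$. Our series is therefore bounded by a fixed power of $\zeta(1+\varepsilon)\prod_iL(1+\varepsilon,\Pi_i\times\widetilde\Pi_i)$. By Li's theorem \cite{Li}, each of these $L$-values is bounded by an arbitrarily small power of the conductor.
\end{proof}

\begin{lemma}\label{lem.det}
Let $c,c'$ be coprime positive integers, and let $X_1,\dots,X_4\ge1$ satisfy
\[P:=cX_1X_2=c'X_3X_4,\qquad X_iX_j\ll P\quad(i\le2<j).\]
For a Schwartz function $f$ on $\R^4$ put $f^*(x)=f(x_1/X_1,\dots,x_4/X_4)$, and for $n\ne0$ put
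\[N(n)=\sum_{\substack{x\in\Z^4\\cx_1x_2-c'x_3x_4=n}}f^*(x),\qquad I(n)=\int_{\R^4}f^*(x)\,\delta_0(cx_1x_2-c'x_3x_4-n)\dd x,\]
where $\delta_0$ is the Dirac mass. Then
\[\sum_{\substack{n\neq0\\(n,cc')=1}}\Big|N(n)-C_{cc'}\,I(n)\sum_{g\mid n}\frac1g\Big|^8\ll_\varepsilon\|f\|_*^8\,P^{5+\varepsilon}.\]
Here $C_Q=\zeta(2)^{-1}\prod_{p\mid Q}(1+1/p)^{-1}$, and $\|\cdot\|_*$ is a fixed Schwartz seminorm.
\end{lemma}

\begin{proof}
By changing signs we may restrict to $n>0$, and we may assume that $\|f\|_*=1$. Let $Q=cc'$, and choose $\gamma_0\in\mathrm{SL}_2(\Z)$ with bottom row $(c',c)$. The solutions $x$ correspond to the matrices
\[\begin{pmatrix}x_1&x_3\\c'x_4&cx_2\end{pmatrix}\in\Delta_n\gamma_0.\]
Let $A,A'\in G$ be diagonal, with upper left entries $(X_1X_3/P)^{1/2}$ and $(X_3/X_1)^{1/2}$. View $f$ as a function on matrices, with its variables arranged as above, and put $f_n(g)=f(\sqrt{n/P}\,g)$. Then
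\[N(n)=K(A,\gamma_0A'),\qquad\text{where}\quad K(x,x')=\sum_{M\in\Delta_n}f_n(n^{-1/2}x^{-1}Mx').\]
This is the kernel of $n^{1/2}\pi(f_n)T_n$. The constants contribute $\sum_{d\mid n}d\cdot\int_G f_n/\mathrm{vol}(\Gamma\backslash G)$ to $K$, which is the stated main term. Call the remainder $\mathcal E(n)$.

By Taylor's formula in local coordinates, there are finitely many left invariant differential operators $\mathcal D_i$ and real functions $\psi_i\in C_c^3(G)$ such that $\phi(1)=\sum_i\int_G(\mathcal D_i\phi)\psi_i$ for all smooth $\phi$. Apply this in both variables of $K$. It expresses $\mathcal E(n)$ as a sum of $O(1)$ terms
\begin{equation}\label{eq.kernel}
n^{1/2}\int_G\tilde f_n(g)\,(\pi(g)T_n\Psi',\Psi)_{L^2}\dd g.
\end{equation}
Here $\tilde f_n$ is obtained from $f_n$ by left and right invariant differentiation. The functions $\Psi$ and $\Psi'$ are the projections to $L_0^2$ of
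\[\sum_{\gamma\in\Gamma}\psi_i(A^{-1}\gamma g)\qquad\text{and}\qquad\sum_{\gamma\in\Gamma}\psi_j((\gamma_0A')^{-1}\gamma g),\]
and do not depend on $n$.

We claim that $\Psi$, $\Psi'$ and their derivatives of order at most three have bounded $L^2$ norms. By unfolding, it suffices to show that only $O(1)$ elements $\gamma\in\Gamma$ are conjugated into a fixed compact set by $A$, or by $\gamma_0A'$. In the first case the diagonal entries of $\gamma$ are bounded, and
\[\gamma_{12}\ll X_1X_3/P\ll1,\qquad\gamma_{21}/Q\ll X_2X_4/P\ll1.\]
In the second case put $\gamma'=\gamma_0^{-1}\gamma\gamma_0$. Then $c\mid\gamma'_{12}$ and $c'\mid\gamma'_{21}$, the diagonal entries of $\gamma'$ are bounded, and
\[\gamma'_{12}/c\ll X_2X_3/P\ll1,\qquad\gamma'_{21}/c'\ll X_1X_4/P\ll1.\]
This proves the claim.

Invariant vector fields are linear in the matrix entries, so $\tilde f_n(g)\ll(1+\sqrt{n/P}\,|g|)^{-10}$. The set $|g|\le r$ has volume $O(r^2)$, and is empty for $r<1$. By \eqref{eq.decay}, the term \eqref{eq.kernel} is therefore
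\[\ll n^{1/2}\min\{(P/n)^{5/8},(P/n)^5\}\,\cS(T_n\Psi').\]
Its eighth power is $\ll P^{5+\varepsilon}n^{-1-\varepsilon}\cS(T_n\Psi')^8$. Now apply Lemma \ref{lem.eighth} to $\Psi'$ and $\partial\Psi'$, and note that $Q\le P^2$.
\end{proof}

Lastly we recall some standard consequences of the prime number theorem. Fix $0<t<x$, and consider the integers $n$ near $X^x$ with $\rho(n,t)=1$. Those with $\mu(n)=-1$ and those with $\mu(n)=1$ have densities asymptotic to
\[\frac{\omega_-(x/t)}{t\log X}\qquad\text{and}\qquad\frac{\omega_+(x/t)}{t\log X},\]
where $2e^\gamma\omega_-$ and $2e^\gamma\omega_+$ are the upper and lower functions of the linear sieve (see \cite[Chapters 11 and 12]{FI}). Thus
\begin{equation}\label{eq.parity}
\omega_+(u)\le\tfrac12e^{-\gamma}\le\omega_-(u),\qquad \omega_-(u)-\omega_+(u)=\varrho(u-1)/u.
\end{equation}
Here $\varrho$ is Dickman's function, and $\varrho(3.5)<0.017$. The sum $\omega=\omega_-+\omega_+$ is Buchstab's function. It satisfies $\omega\ge1/2$ and (see \cite{CG})
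\begin{equation}\label{eq.buch}
\begin{gathered}
\omega(u)\le0.568\quad(u\ge1.8),\qquad\omega(u)\ge0.56\quad(u\ge2.46),\\
0.5612\le\omega(u)\le0.5617\quad(u\ge5).
\end{gathered}
\end{equation}

\section{Type I and Type II sums}\label{sec.sums}

Fix smooth functions $W,\Phi\ge0$ of integral $1$, supported in $[1/2,1]$ and $[1,2]$ respectively. Put
\[w(n)=H\sum_{j\in\Z}W\big(H(an/q+j)\big)=1+\sum_{h\ne0}\widehat W(h/H)\,e(han/q).\]
Then $0\le w(n)\ll H$, and $w(n)\ne0$ implies that $0<\|an/q\|\le1/H$.

\begin{lemma}\label{lem.I}
We have
\[\sum_{m\le D}\Big|\sum_r\Phi(mr/X)(w(mr)-1)\Big|\ll X^{1-\eta/3}.\]
\end{lemma}

\begin{proof}
Truncate at $|h|\le HX^\varepsilon$, sum over $r$, and put $l=|h|m$. By Vinogradov's lemma the left side is
\[\ll X^{2\varepsilon}\sum_{l\le HDX^\varepsilon}\min\Big\{\frac{HX}l,\frac1{\|al/q\|}\Big\}\ll X^{4\varepsilon}\Big(\frac{HX}q+HD+q\Big)\ll X^{1-\eta+4\varepsilon}.\qedhere\]
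\end{proof}

In the next statement the conditions on $y$ and $s$ need only hold up to $O(1/\log X)$.

\begin{proposition}\label{prop.II}
Let $U=X^{1/3+y}$ and $V=X/U$. Let $\alpha_u$ be divisor bounded and supported on $u\asymp U$. The estimate
\[\sum_{v\ll V}\Big|\sum_u\alpha_u(w(uv)-1)\Big|\ll X^{1-\eta/3}\]
holds if
\begin{itemize}
\item[(a)] $2\eta\le y\le1/300$.
\end{itemize}
Suppose instead that $1/300\le y\le s-\kappa$, and put $S=X^s$ and $R=U/S$. Suppose that $\alpha_u=\sum_{u=pr}\beta_p\beta'_r$, with divisor bounded coefficients supported on $S\le p<2S$ and $r\asymp R$. Then the estimate holds in each of the following cases:
\begin{itemize}
\item[(b)] $16s+3y\le2-\kappa$, and $\beta'_r=\psi(r/R)$, where $\psi(x)$ is supported on $x\asymp1$ and $\psi^{(j)}\ll_jX^{j\eta}$;
\item[(c)] $13s+20y\le2-\kappa$, and $\beta'$ is supported on integers with no prime factor below $S$;
\item[(d)] $4y+\kappa\le s\le1/3-5y-\kappa$, and $\beta'$ is supported on primes $r\ge S$.
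\end{itemize}
\end{proposition}

\begin{proof}
Put $Y=X^y$. In all cases $y<1/9$, and $H=X^\eta U/Y$. Choose an even Schwartz function $B\ge0$ which is at least $1$ on a large fixed interval, and for which $\widehat B$ is supported in a small fixed neighborhood of $0$. Let
\[\Xi(n)=\frac1V\sum_{v\in\Z}B(v/V)e(anv/q)=\sum_{j\in\Z}\widehat B\big(V(j-an/q)\big).\]
By Cauchy's inequality it suffices to prove that
\begin{equation}\label{eq.disp}
\sum_n\Xi(n)\sum_{u,u'}\alpha_u\overline{\alpha_{u'}}\sum_{\substack{hu-h'u'=n\\hh'\ne0}}\widehat W(h/H)\overline{\widehat W(h'/H)}\ll U^2X^{-\eta+\varepsilon}.
\end{equation}
We call a contribution of this size \emph{acceptable}.

\medskip
\noindent\emph{First reductions.} The term $n=0$ is $O(UHX^\varepsilon)$, which is acceptable. The function $\Xi$ is bounded, and vanishes unless $\|an/q\|\le1/V$. Since
\[Z:=UH/q=q/V=X^{y+\eta/2},\]
we may restrict $n$ to the set $\mathcal N=\cH(X^\eta Z)\setminus\{0\}$, which has $\la Y^2$ elements. We may then drop the condition $hh'\ne0$, at a cost $\la Y^2U$.

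In cases (b)--(d) we may also discard any terms in which $n$ and $uu'$ share a prime factor $\ge S$. Indeed, suppose that such a prime divides $u$. Given $n$, there are $\la HU/S$ choices for $(h,u)$, and these determine $h'u'$. The total is
\begin{equation}\label{eq.triv}
\la Y^2UH/S+Y^2U\la U^2X^{-\kappa}.
\end{equation}

\medskip
\noindent\emph{Main terms.} For real $u,u'\asymp U$ put
\begin{align*}
J(n;u,u')&=\iint\widehat W(h/H)\overline{\widehat W(h'/H)}\,\delta_0(hu-h'u'-n)\dd h\dd h'\\
&=H^2\int W(Hu\xi)W(Hu'\xi)e(-n\xi)\dd\xi.
\end{align*}
This is $O(H/U)$, and it decays rapidly for $|n|>UH$. We claim that
\begin{equation}\label{eq.mainterm}
\sum_{g\le X}\frac1g\sup_{u,u'}\Big|\sum_{n\ne0,\ g\mid n}\Xi(n)J(n;u,u')\Big|\ll X^\varepsilon\frac HU.
\end{equation}
Insert the definition of $\Xi$, restore the term $n=0$, and apply Poisson summation in $n$. Since $W$ is supported away from $0$, the inner sum is
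\[\ll\frac HU+\frac{H^2}{gV}\sum_vB(v/V)\,\#\{m\equiv agv\ (\mathrm{mod}\ q):\ 0<m\ll g/Z\}.\]
The last set is empty unless $g\gg Z$. Consider a dyadic range $g\asymp g_0\gg Z$. There are $O(g_0/Z)$ choices for $m$, and each fixes $gv$ modulo $q$. Hence the weighted number of triples $(g,v,m)$ with $v\neq0$ is $\ll X^\varepsilon(g_0/Z)^2$. For $v=0$ it is $\ll g_0^2/(Zq)$, which is smaller. As $H^2/(VZ^2)=H/U$, this proves \eqref{eq.mainterm}.

\medskip
\noindent\emph{Case} (b). The equation is $phr-p'h'r'=n$. By \eqref{eq.triv} we may assume that $(n,pp')=1$, which forces $p\ne p'$. Apply Lemma \ref{lem.det} with
\[(c,c')=(p,p'),\qquad(X_1,X_2,X_3,X_4)=(H,R,H,pR/p').\]
Here $P\asymp UH$ and $\|f\|_*\la1$, and the hypotheses hold because $R\le H\le U$.

The singular integral is
\[I(n)=\iint\psi(r/R)\overline{\psi(r'/R)}\,J(n;pr,p'r')\dd r\dd r'.\]
In the sum of the main terms we may drop the condition $(n,pp')=1$, at the cost \eqref{eq.triv}. That sum is then $O(UHX^\varepsilon)$ by \eqref{eq.mainterm}. By H\"older's inequality, the error terms contribute
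\[\la S^2(Y^2)^{7/8}(UH)^{5/8}\la U^2X^{(16s+3y-2)/8},\]
which is acceptable.

\medskip
\noindent\emph{Poisson summation in the other cases.} Let $g=(u,u')$. There are no solutions unless $g\mid n$. In that case $h'$ runs over a residue class modulo $u/g$, and the sum over $h,h'$ equals
\begin{equation}\label{eq.poisson}
g\sum_{k\in\Z}e\Big(k\,\frac{(n/g)\overline{(u'/g)}}{u/g}\Big)\int\widehat W\Big(\frac{u'\xi}H+\frac n{uH}\Big)\overline{\widehat W\Big(\frac{u\xi}H\Big)}e(kg\xi)\dd\xi.
\end{equation}
In cases (c) and (d) we first use \eqref{eq.triv} to impose $g=1$. In case (c) we also impose $p\nmid n$, where $u=pr$.

The term $k=0$ is $gJ(n;u,u')$. For this term the condition $p\nmid n$ may be removed again, at the same cost. There are $O(U^2/g^2)$ pairs $(u,u')$ for each $g$, so by \eqref{eq.mainterm} the total is $O(UHX^\varepsilon)$.

In the other terms we may assume that $|k|\le X^\eta Y/g$ and $|\xi|\la1/Y$. For fixed $\xi$, the integrand is a smooth function of $\log u$, $\log u'$ and $n/UH$, whose derivatives of each fixed order are $\la1$. Fourier inversion separates these variables at a cost $\la1$. It twists the coefficients by imaginary powers of $u$ and $u'$, and so preserves their factorization.

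\medskip
\noindent\emph{Case} (a). By \cite[Theorem 2]{DFI}, for $b\ne0$ and arbitrary coefficients,
\[\sum_{\substack{m,n\asymp M\\(m,n)=1}}x_mx'_n\,e(b\overline m/n)\ll\|x\|_2\|x'\|_2\,(|b|+M^2)^{3/8}M^{11/48+\varepsilon}.\]
We use this with $M=U/g$ and $b=kn/g$, so that $|b|\la M^2$. The terms with $k\ne0$ contribute
\[\la\sum_g\frac gY\cdot\frac Yg\cdot Y^2(U/g)^{2-1/48}\ll U^2X^{1/150-1/144},\]
which is acceptable.

\medskip
In cases (c) and (d) it remains to show that
\begin{equation}\label{eq.K}
\cK:=\sum_{0<|k|\le X^\eta Y}\ \sum_{n\in\mathcal N}c_kc'_n\sum_{(u,u')=1}\alpha_u\alpha'_{u'}\,e(kn\overline{u'}/u)\la YU^2X^{-\kappa/16}.
\end{equation}
Here $c_k$ and $c'_n$ are bounded, $\alpha$ and $\alpha'$ are as in the statement, and in case (c) the condition $p\nmid n$ is understood. Note that $|k|<S$.

\medskip
\noindent\emph{Case} (c). Let $b=kn$ run over its $\la Y^3$ values, with multiplicity. Apply Cauchy's inequality with $r$ and $u'$ outside. For a smooth majorant $\psi_0$ with compact support in $(0,\infty)$, we get
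\[|\cK|^2\la RU\sum_{p_1,p_2}\ \sum_{\substack{b_1,b_2\\p_i\nmid b_i}}\Big|\sum_{(u',p_1p_2r)=1}\psi_0\Big(\frac rR\Big)B\Big(\frac{u'}U\Big)e\Big(\frac{(b_1p_2-b_2p_1)\overline{u'}}{p_1p_2r}\Big)\Big|,\]
where the inner sum is over $r$ and $u'$.

If $p_1=p_2$, then by the support of $\widehat B$ the sum over $u'$ is a bounded multiple of a Ramanujan sum. It is therefore $O((b_1-b_2,p_1r))$. These terms contribute
\[\la RU(Y^3U^2+Y^6U)\la(YU^2)^2X^{-\kappa}.\]

Now fix $p_1\ne p_2$. Put $c=p_1p_2$ and $m=b_1p_2-b_2p_1$, so that $(m,c)=1$. We apply Lemma \ref{lem.det} with
\[c'=1,\qquad(X_1,X_2,X_3,X_4)=(R,U,cR,U),\qquad P=cRU\asymp SU^2.\]
Its hypotheses hold, and $|m|\la P$. Take
\[f(\xi)=\psi_0(\xi_1)B(\xi_4)\phi(\xi_3/\xi_1)\chi_0(\xi_1\xi_2-\xi_3\xi_4).\]
Here $\widehat\phi$ is smooth and supported in $(1/2,3/2)$, with $\widehat\phi(1)=1$. The smooth cutoff $\chi_0$ equals $1$ on the range of $-m/P$. Thus $\|f\|_*\la1$. By Poisson summation,
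\[\sum_{x:\ xu'\equiv m\ (\mathrm{mod}\ cr)}\phi\Big(\frac x{cr}\Big)=\begin{cases}e(m\overline{u'}/cr)&\text{if }(u',cr)=1,\\0&\text{otherwise},\end{cases}\]
because only frequencies divisible by $(u',cr)$ occur. So the sum over $r$ and $u'$ is exactly $N(-m)$. Moreover $I(-m)=0$, since $\int\phi=0$.

Let $\nu(m)$ be the number of quadruples $(k_1,n_1,k_2,n_2)$ giving rise to $m$. Clearly $\sum\nu(m)\la Y^6$. We claim that also $\sum\nu(m)^2\la Y^6$. This sum counts the solutions of
\[k_1n_1-k_1'n_1'=p_1j,\qquad k_2n_2-k_2'n_2'=p_2j\qquad(j\in\Z).\]
For $j=0$ the divisor bound gives $\la Y^6$ solutions. By Lemma \ref{lem.lattice} there are $\la(1+Y^2/S)^2\ll Y^2$ other values of $j$.

Fix one of them and consider $kn-k'n'=p_ij$. Write $k=dk_0$ and $k'=dk_0'$, where $d=(k,k')$ divides $p_ij$. Two solutions $(n,n')$ differ by a multiple of $(k_0',k_0)$. By Lemma \ref{lem.lattice} there are thus $\la(1+Y/\max\{|k_0|,|k_0'|\})^2$ of them. Summing over $d,k_0,k_0'$ gives $\la Y^2$ solutions for each of the two equations, and the claim follows.

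H\"older's inequality and Lemma \ref{lem.det} now give
\[\sum_m\nu(m)|N(-m)|\le\Big(\sum\nu\Big)^{3/4}\Big(\sum\nu^2\Big)^{1/8}\Big(\sum_{(m,c)=1}|N(-m)|^8\Big)^{1/8}\la Y^{21/4}P^{5/8}.\]
The terms with $p_1\ne p_2$ therefore contribute
\[\la RUS^2Y^{21/4}(SU^2)^{5/8}=(YU^2)^2X^{(13s+20y-2)/8}\]
to $|\cK|^2$. This proves \eqref{eq.K}.

\medskip
\noindent\emph{Case} (d). This time write $u'=pr$. Let $\nu_u(x)$ count the pairs $(n,r)$ with $n\overline r\equiv x\pmod u$. Then
\[\cK\la\sum_u\sum_{x\ \mathrm{mod}\ u}\nu_u(x)|L_u(x)|,\qquad L_u(x)=\sum_k\sum_{p\nmid u}c_k\beta_p\,e(xk\overline p/u).\]
We have $\sum_u\sum_x\nu_u\la UY^2R$. Next, consider the congruence $n_1r_2\equiv n_2r_1\pmod u$. Since $r_1,r_2$ are prime, equality holds in $\la Y^2R$ cases. Otherwise there are $O(X^\varepsilon)$ choices for $u$. Since $Y^2\le S$, we get
\[\sum_u\sum_x\nu_u(x)^2\la UY^2R+(Y^2R)^2\ll UY^2R.\]
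Similarly, if $k_1/p_1+k_2/p_2=k_3/p_3+k_4/p_4$ with $0<|k_i|<S$, then each prime occurs at least twice. So this equation has $\la Y^2S^2$ solutions, and
\[\sum_u\sum_x|L_u(x)|^4\la U(UY^2S^2+Y^4S^4).\]
By H\"older's inequality,
\[|\cK|^4\la(UY^2R)^3\,U(UY^2S^2+Y^4S^4)=(YU^2)^4\Big(\frac{Y^4}S+\frac{Y^6S}U\Big).\]
This gives \eqref{eq.K} and completes the proof.
\end{proof}

When we apply Proposition \ref{prop.II}, there will be a weight $\Phi(uv/X)$. There will also be boundedly many conditions confining a prime to an interval which depends on another variable. After a dyadic decomposition, the weight is removed by Mellin inversion, truncated at height $X^\eta$. The conditions are removed by completing the sum over the prime, at the cost of a power of $\log X$ (see \cite[\S3.2]{Har}). In our use of (b), no such condition involves $r$. We perform these steps without further comment.

\section{Counting prime denominators}\label{sec.sieve}

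For an arithmetic function $F$ write
\[\av F=\frac{\log X}X\sum_n\Phi(n/X)F(n).\]
We call $F$ \emph{regular} if $\av{Fw}=\av F+O(\kappa)$, and \emph{negligible} if $\av{|F|(w+1)}=O(\kappa)$. Here $q$ is large, and the implied constants do not depend on $\kappa$ or $\eta$. Our aim is to show that $\av{\one_{\mathbb P}w}\gg1$, where $\one_{\mathbb P}$ is the indicator function of the primes. We use the three exponents
\[z_0=\frac2{33},\qquad z_1=\frac2{19},\qquad z=\frac3{25}.\]

\begin{lemma}\label{lem.neg}
Let $\mathcal M$ be a set of integers $m\le X^{3/5}$ with $\sum_{m\in\mathcal M}1/m\ll\kappa$. Let $F$ be bounded, and supported on integers $n$ with $\rho(n,1/400)=1$ which either have a divisor in $\mathcal M$ or are not squarefree. Then $F$ is negligible.
\end{lemma}

\begin{proof}
If $m\in\mathcal M$ divides $n$, apply an upper bound sieve of level $X^{1/100}$ to $n/m$ and use Lemma \ref{lem.I}. Now suppose that $p^2\mid n$. The case $|\ell(p)-1/3|\le\kappa$ is of the kind just treated. Smaller $p$ are handled by Lemma \ref{lem.I} with $m=p^2$. Larger $p$ account for $O(X^{2/3-\kappa})$ integers $n$, and for them the bound $w\ll H$ suffices.
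\end{proof}

In particular, we may take for $\mathcal M$ the set of $m$ with $\rho(m,1/400)=1$ and $\ell(m)=1/3+O(\kappa)$.

Let $P^-(d)$ be the least prime factor of $d$, with $P^-(1)=\infty$. We use Buchstab's identity in the following iterated form, valid for $m\le D$:
\begin{equation}\label{eq.buchstab}
\rho(k,t)=\sum_{\substack{k=dr\\md\le D}}\mu(d)-\sum_{\substack{k=dpr,\ p<P^-(d)\\md\le D<mdp}}\mu(d)\rho(r,\ell(p)).
\end{equation}
Here $p$ and all prime factors of $d$ are less than $X^t$. To verify it, expand $\rho(k,t)$ by M\"obius inversion and list the prime factors of each divisor in decreasing order. Then group the divisors exceeding $D/m$ according to the first initial segment $dp$ which exceeds $D/m$.

\begin{lemma}\label{lem.fund}
Let $\lambda_m$ be bounded and supported on $m\le D$ with $\rho(m,1/400)=1$. Then $\sum_{m\mid n}\lambda_m\rho(n/m,z_0)$ is regular.
\end{lemma}

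\begin{proof}
Insert \eqref{eq.buchstab}. The first sum is covered by Lemma \ref{lem.I}. In the second put $v=md$, $u=pr$, $y=2/3-\ell(v)$ and $s=\ell(p)$. Then
\[2\eta\le y<s+2\eta,\qquad\ell(r)=1/3+y-s+o(1).\]
The terms with $y\le1/300$ are covered by Proposition \ref{prop.II}(a). Of the others, those with $y>s-\kappa$ are negligible, by Lemma \ref{lem.neg} applied to the divisor $r$. The rest satisfy $13s+20y\le33z_0-20\kappa$, and are covered by Proposition \ref{prop.II}(c).
\end{proof}

\subsection*{A minorant for the primes}
Define
\[F_1(n)=\frac{\rho(n,z)}2\Big(\sum_{\substack{m\mid n\\m\le X^{1/3}}}\mu(m)+\sum_{\substack{m\mid n\\m\le D}}\mu(m)\Big).\]
Let $\mathcal D$ be the set of $d\le X^{1/3-\eta}$ which are products of two distinct primes $\ge X^z$, and put
\[F_2(n)=\tfrac12\rho(n,z_0)\,\#\{(d_1,d_2)\in\mathcal D^2:\ d_1d_2\mid n\}.\]
Let $F_3$ be the indicator function of the products $prv$ of three primes for which $s=\ell(p)$ and $y=\ell(pr)-1/3$ satisfy
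\begin{equation}\label{eq.F3}
y>0,\qquad\max\{z,4y\}<s<\min\{1/3-5y,\ 1/6+y/2\}.
\end{equation}
The function $F_2$ is regular by Lemma \ref{lem.fund}. The function $F_3$ is regular by Proposition \ref{prop.II}(a) and (d), with Lemma \ref{lem.neg} used near the boundary of \eqref{eq.F3}.

\begin{lemma}\label{lem.comb}
Let $n\in[X,2X]$ be squarefree with $\rho(n,z)=1$, and suppose that no divisor $d$ of $n$ satisfies $|\ell(d)-1/3|\le\kappa$. Put $M(n)=\sum_{d\mid n,\,d\le X^{1/3}}\mu(d)$. Then
\[F_1(n)=\tfrac12(1-\mu(n))M(n)\qquad\text{and}\qquad F_1(n)-F_2(n)+F_3(n)\le\one_{\mathbb P}(n).\]
\end{lemma}

\begin{proof}
For $m\mid n$ we have $m\le D$ if and only if $n/m>X^{1/3}$. So the second sum in $F_1$ is $-\mu(n)M(n)$, which gives the identity. The inequality is now clear if $\mu(n)=1$ or if $n$ is prime. If $F_3(n)=1$ then $M(n)=-1$. It remains to show that $M(n)\le F_2(n)$ for composite $n$ with $\mu(n)=-1$.

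Form a graph whose vertices are the prime factors of $n$ below $X^{1/3}$. Join two vertices when their product is below $X^{1/3}$. There is at least one vertex. Since $3z>1/3$,
\[M(n)=1-\#\{\text{vertices}\}+\#\{\text{edges}\},\]
while $F_2(n)$ is the number of unordered pairs of disjoint edges.

The least prime $p_0$ is joined to every other vertex which is not isolated. Hence $M(n)=i-j$, where $i$ counts the edges avoiding $p_0$, and $j$ counts the isolated vertices other than $p_0$. If at least four vertices are not isolated, then each edge avoiding $p_0$ is disjoint from some edge through $p_0$, and so $i\le F_2(n)$. Otherwise $i=0$, or the edges form a single triangle and $i=1$. In the last case the three primes have product between $X^{3z}$ and $X^{1/2}$. The cofactor is at most $2X^{0.64}$ and has a positive even number of prime factors. One of them is an isolated vertex, and so $j\ge1$.
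\end{proof}

Both $F_1$ and $F_3$ vanish when $\rho(n,z)=0$. Lemmas \ref{lem.neg} and \ref{lem.comb} therefore give
\begin{equation}\label{eq.lower}
\av{\one_{\mathbb P}w}\ge\av{F_1w}-\av{F_2}+\av{F_3}-O(\kappa).
\end{equation}

We next estimate the three unweighted means. Up to $O(\kappa)$, the sum of $1/d$ over $d\in\mathcal D$ is
\[\sigma=\int_2^{25/9}\frac{\log(u-1)}u\dd u,\qquad0.098<\sigma<0.099.\]
Insert the identity of Lemma \ref{lem.comb} into $\av{F_1}$, and sum first over $n/d$. The divisors with $\mu(d)=1$ produce $\omega_-$, and the primes $d$ produce $\omega_+$. Hence by \eqref{eq.parity} and \eqref{eq.buch}, for small $\kappa$,
\begin{align}
\av{F_1}&\ge\frac{e^{-\gamma}}{2z}\Big(1-\log\frac{25}9+\sigma\Big)-O(\kappa)>0.178,\label{eq.m1}\\
\av{F_2}&\le\frac{0.5617}{2z_0}\,\sigma^2+O(\kappa)<0.046.\label{eq.m2}
\end{align}
The mean $\av{F_3}$ tends to the integral of $1/(s(1/3+y-s)(2/3-y))$ over \eqref{eq.F3}. By concavity of the logarithm, the part with $y\le0.03$ gives
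\[\int_{1/3}^{1/3+0.03}\frac{\log(x/z-1)}{x(1-x)}\dd x\ge\frac{0.03}{0.2314}\cdot\frac{0.5753+0.7069}2>0.083.\]
The rest contains the triangle with vertices $(y,s)=(0.03,0.12)$, $(0.03,0.18)$, $(1/27,4/27)$. Its area exceeds $0.00021$, and the integrand exceeds $46$ on it. Thus
\begin{equation}\label{eq.m3}
\av{F_3}>0.092.
\end{equation}

\subsection*{The irregular part of $F_1$}
Since $z>z_0$, Lemma \ref{lem.fund} does not apply to $F_1$. We now isolate the terms which we cannot evaluate. Put
\[s_y=\max\Big\{y,\frac{2-20y}{13}\Big\}\ge z_0,\]
and define
\[\cR_1=\{(t,y):y<t<z,\ 16t+3y>2\},\qquad\cR_2=\{(t,y):s_y<t<z,\ 16t+3y\le2\}.\]
For a prime $p$ and an integer $r$, with $t=\ell(p)$ and $y=\ell(pr)-1/3$, let
\[\epsilon(p,r)=\begin{cases}-\rho(r,t)&\text{if }(t,y)\in\cR_1,\\\rho(r,s_y)-\rho(r,t)&\text{if }(t,y)\in\cR_2,\\0&\text{otherwise.}\end{cases}\]
Let $\chi(v)=1$ if the prime factors of $v$ which are $\ge X^z$ have product at most $X^{1/3}$, and let $\chi(v)=0$ otherwise. Put $\lambda(v)=\frac12\mu(v)(1+\chi(v))$ and
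\[E(n)=\sum_{n=vpr}\epsilon(p,r)\lambda(v)\rho(v,\ell(p)).\]

\begin{lemma}\label{lem.irr}
The function $F_1-E$ is regular.
\end{lemma}

\begin{proof}
In $F_1$ write $\rho(n,z)=\rho(m,z)\rho(n/m,z)$, apply \eqref{eq.buchstab} to the second factor, and put $v=md$. This gives
\[F_1(n)=\sum_{v\mid n,\ v\le D}\lambda(v)-\sum_{\substack{n=vpr,\ v\le D<vp\\p<\min\{P^-(v),X^z\}}}\lambda(v)\rho(r,\ell(p)).\]
The first sum is regular by Lemma \ref{lem.I}. In the second put $t=\ell(p)$ and, for now, $y=2/3-\ell(v)$. As in Lemma \ref{lem.fund}, we need only consider $1/300<y\le t-\kappa$. We retain the terms with $16t+3y>2-\kappa$. Among the others, those with $t\le s_y-\kappa$ satisfy $13t+20y\le2-\kappa$, and are covered by Proposition \ref{prop.II}(c). In the remaining terms we write
\[\rho(r,t)=\rho(r,s_y-\kappa)-\big(\rho(r,s_y-\kappa)-\rho(r,t)\big)\]
and retain the second part.

We claim that the first part is regular. Apply \eqref{eq.buchstab} to $\rho(r,s_y-\kappa)$ with $m=v$, and put $y'=y-\ell(d)\ge2\eta$. The first sum in \eqref{eq.buchstab} gives factorizations $n=(vd)\cdot p\cdot r'$ with no condition on $r'$. Since $y'\le y$, these are covered by Proposition \ref{prop.II}(a) or (b).

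The second sum gives factorizations $n=(vd)\cdot p'\cdot(pr')$ in which $p'$ is the least prime factor of $n$. With $s=\ell(p')$, we have $s<s_y-\kappa$ and $y'<s+2\eta$. As before, we may assume that $1/300<y'\le s-\kappa$. Proposition \ref{prop.II}(c) then applies provided that $13s+20y'\le2-\kappa$. This is clear if $s_y=(2-20y)/13$. If $s_y=y$, then $y'<s<y$ forces $d>1$. Hence $\ell(d)>s$ and $s+y'<y<z_1$, so that
\[13s+20y'<\tfrac{33}2(s+y')<\tfrac{33}{19}.\]
This proves the claim.

The retained terms differ from $E$ in three ways. Their conditions involve $\kappa$, the definition of $y$ differs by $o(1)$, and they exclude $p\mid v$. For squarefree $n$, this matters only if $(t,y)$ is within $O(\kappa)$ of the boundary of $\cR_1$ or $\cR_2$, or if $r$ has a prime factor $p'$ with $\ell(p')=s_y+O(\kappa)$. The reciprocals of the corresponding integers $pr$ have sum $O(\kappa)$. So the difference is negligible by Lemma \ref{lem.neg}.
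\end{proof}

We majorize $|E|$ by a regular function. Given $(t,y)\in\cR_1\cup\cR_2$, let $i$ count the primes $p'\mid v$ with $z_0\le\ell(p')<\min\{t,z_1\}$. Let $j$ count those with $t\le\ell(p')<z$. Put
\[\vartheta_0(v)=\frac{\rho(v,z_0)}2\left(1-i+\binom i2\right),\qquad\vartheta_1(v)=\rho(v,z_0)\cdot\begin{cases}\frac16\binom j2&\text{if }y\le0.093,\\[2pt]\frac14j&\text{if }y>0.093.\end{cases}\]
Clearly $\frac12\rho(v,t)\le\vartheta_0(v)$. If $n\ge X$ and $\mu(v)\chi(v)\rho(v,t)\ne0$, then $jz\ge1/3-y$. So $j\ge2$, and $j\ge3$ when $y\le0.093$. Hence $\frac12|\mu(v)|\chi(v)\rho(v,t)\le\vartheta_1(v)$, and
\[|E(n)|\le E^+(n):=\sum_{n=vpr}|\epsilon(p,r)|\big(\vartheta_0(v)+\vartheta_1(v)\big).\]
Expand $i$, $j$ and the binomial coefficients as sums over divisors $b$ of $v$. Then $E^+$ has the form in Lemma \ref{lem.fund}, with $m=prb$ and
\[\ell(m)\le\tfrac13+\max\{z+2z_1,\ 0.093+2z\}<0.6664.\]
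So $E^+$ is regular. With Lemma \ref{lem.irr}, this gives
\begin{equation}\label{eq.F1w}
\av{F_1w}\ge\av{F_1}-\av{E+E^+}-O(\kappa).
\end{equation}

\begin{lemma}\label{lem.num}
For large $q$ we have $\av{E+E^+}<0.215$.
\end{lemma}

\begin{proof}
We sum first over $v$, then over $r$, and then over $p$. This gives
\begin{equation}\label{eq.integral}
\av{E+E^+}\le\iint_{\cR_1\cup\cR_2}\Omega(t,y)\Theta(t,y)\dd y\frac{\dd t}t+o(1).
\end{equation}
Here $\Omega/\log X$ is the density of $|\epsilon(p,\cdot)|$. With $x=1/3+y-t$, we have
\[\Omega=\frac{\omega(x/t)}t\ \text{ on }\cR_1,\qquad\Omega=\frac{\omega(x/s_y)}{s_y}-\frac{\omega(x/t)}t\ \text{ on }\cR_2.\]
The quantity $\Theta/\log X$ is the density of $\vartheta_0+2\vartheta_1$ near $X^{2/3-y}$, plus the absolute value of the density of $\frac12\mu(v)\rho(v,t)$ there. By \eqref{eq.parity}, the latter contributes at most $\varrho(3.5)/(2\cdot0.54)<0.02$ to $\Theta$.

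Put $\xi=\log(\min\{t,z_1\}/z_0)$. The last bound in \eqref{eq.buch} gives
\[\Theta\le\Theta_0(t)+4.64\log(z/t)\one_{y>0.093},\]
where
\[\Theta_0(t)=4.64\left(1-\xi+\tfrac12\xi^2\right)+1.55\log^2(z/t)+0.02.\]
On both regions $y>(2-13t)/20$. Therefore $x/t>1.96$, and $x/t>2.46$ when $t\le z_1$. We split \eqref{eq.integral} into three parts.

\smallskip
(i) \emph{The contribution of $\Theta_0$ for $t\le z_1$.} Only $\cR_2$ occurs, with $(2-13t)/20<y<t$ and $0<\xi\le\log(33/19)<0.5521$. By \eqref{eq.buch},
\[\int\Omega\dd y\le1.65\left(0.568\xi-0.56(1-e^{-\xi})\right)\le1.65\left(0.008\xi+0.28\xi^2-0.08\xi^3\right).\]
Also $\Theta_0\le5.39-6.75\xi+3.87\xi^2$. Integrating the product of these polynomials over $[0,0.5521]$ gives less than $0.083$.

\smallskip
(ii) \emph{The contribution of $\Theta_0$ for $t>z_1$.} Here $\Theta_0\le2.84$. The region $\cR_2$ is given by $(2-13t)/20<y\le(2-16t)/3$, and $\cR_1$ by $(2-16t)/3<y<t$. Therefore
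\[\int\Omega\dd y\le0.568\Big(A(t)+\frac{19t-2}{3t}\Big)-\frac12\cdot\frac{34-281t}{60t},\]
where
\[A(t)=\int_{(2-13t)/20}^{(2-16t)/3}\frac{\dd y}{s_y}=\begin{cases}0.65\log\dfrac t{z_0}+\log\dfrac{2-16t}{3z_0}&\text{if }t\le5/44,\\[10pt]0.65\log\dfrac{39t}{320t-34}&\text{if }t\ge5/44.\end{cases}\]
The first expression is concave in $t$. The mean of $t$ over $[z_1,5/44]$ with respect to $\dd t/t$ is $0.10939\ldots$, and at that point $A<0.702$. The second expression is convex in $\log t$, and its endpoint values are less than $0.409$ and $0.0402$. By Jensen's inequality and the trapezoid bound,
\[\int_{z_1}^zA(t)\frac{\dd t}t\le0.702\log\frac{95}{88}+0.2246\log\frac{132}{125}<0.066.\]
Direct integration gives
\[\int_{z_1}^z\frac{19t-2}{3t^2}\dd t<0.0521,\qquad\int_{z_1}^z\frac{34-281t}{60t^2}\dd t>0.0474.\]
So this part is at most $2.84\,(0.568\cdot0.1181-0.0237)<0.124$.

\smallskip
(iii) \emph{The additional term for $y>0.093$.} In this range $\Omega\le0.568/t$ on both regions. Since $\log(z/t)\le(z-t)/t$, the contribution is at most
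\[4.64\cdot0.568\int_{0.093}^z\frac{(z-t)(t-0.093)}{t^3}\dd t<2.64\cdot0.0028<0.008.\]

Adding the three parts proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.count}]
By \eqref{eq.lower}--\eqref{eq.F1w} and Lemma \ref{lem.num},
\[\av{\one_{\mathbb P}w}\ge0.178-0.046+0.092-0.215-O(\kappa)=0.009-O(\kappa).\]
Fix $\kappa$ so small that the right side is positive, and then fix $\eta$. Since $w\ll H$, there are $\gg X/(H\log X)$ primes $p\in[X,2X]$ with $w(p)\ne0$. This is the assertion, with $\tau=1/3+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply Theorem \ref{thm.count} to the convergents $a/q$ of $\alpha$. The primes obtained satisfy
\[\|\alpha p\|\le X^{-\tau}+2X/q^2=3X^{-\tau}.\]
So any $\theta\in(1/3,\tau)$ is admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $a_0/q_0$ be a fraction in the interval with $q_0=\qm(x)$. Put $Q=\max\{q_0,1/(\delta q_0)\}$, so that $Q\ge\delta^{-1/2}$. On the side of $a_0/q_0$ facing $x$ there is a fraction $a/q$ with $|aq_0-a_0q|=1$ and $4Q<q\le5Q$. Its distance from $a_0/q_0$ is $1/(qq_0)<\delta/4$.

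Theorem \ref{thm.count} gives a prime $p\le2q^{2/(1+\tau)}$ and an integer $b$ with
\[0<|a/q-b/p|\le1/q^2<1/(qq_0).\]
The fraction $b/p$ is not an integer, so it is reduced. It lies within $\delta/2$ of $a_0/q_0$, on the side facing $x$, and hence in the interval. This proves the first assertion, with $c=3/2-2/(1+\tau)$. For an algebraic irrational $x$, Roth's theorem gives $\qm(x)=\delta^{-1/2+o(1)}$, and the second assertion follows.
\end{proof}

\end{document}
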